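\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Disk}{{\mathbb D}}
\newcommand{\Half}{{\mathbb H}}
\newcommand{\Hyp}{{\sf H}}
\newcommand{\en}{{\cal E}}
\newcommand{\st}{{\cal S}}
\newcommand{\Det}{{\cal D}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hit}{hit}
\DeclareMathOperator{\crad}{crad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{center}
{\LARGE\bf The $\lambda$-SAW Converges to SLE\\[1ex] Near Central Charge $-2$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
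\end{center}

\begin{abstract}
The $\lambda$-SAW of Kozdron and Lawler gives a self-avoiding path in $\Z^2$ the weight $x^{\rm length}e^{\lambda m}$, where $m$ is the random walk loop measure of the loops that meet the path. They conjectured that at the critical value of $x$ the path converges to the Schramm--Loewner evolution of central charge $-2\lambda$. This was known for $\lambda=1$, which is the loop-erased random walk. We prove the conjecture for all $\lambda$ in an open interval around $1$. This gives a lattice model for $SLE_\kappa$ for every $\kappa$ near $2$, on both sides of $2$. We also identify the boundary exponent of the partition function.
\end{abstract}

\section{Introduction}

The random walk loop measure assigns mass $4^{-|\ell|}/|\ell|$ to each rooted nearest neighbor loop $\ell$ in $\Z^2$ with $|\ell|>0$ steps. Lawler and Trujillo Ferreras \cite{LTF} showed that its scaling limit is the Brownian loop measure of \cite{LW}. The Brownian loop measure governs the way $SLE_\kappa$ reacts to a change of domain \cite{LSW03,LW}, and the strength of the reaction is the central charge. This suggests using the discrete measure to build lattice paths with a prescribed central charge. Kozdron and Lawler \cite[Section 6]{KL} proposed such a model, the $\lambda$-SAW, and conjectured its scaling limit; see also \cite{KeL}. We will prove their conjecture for an interval of central charges.

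We first describe the model. For a finite set $A\subset\Z^2$, let $D_A$ be the interior of the union of the closed unit squares centered at the points of $A$. We call $A$ a {\em lattice domain} if $D_A$ is connected and simply connected. A {\em state} is a triple $s=(A,a,b)$, where $A$ is a lattice domain and $a,b$ are distinct edges joining $A$ to its complement. We identify these edges with their midpoints, which lie on $\partial D_A$, and we write $a^+,b^+$ for their endpoints in $A$. Let $m_A(E)$ be the loop measure of the loops in $A$ that meet $E$. The partition function of the $\lambda$-SAW is
\begin{equation}\label{Z}
 Z(s)=\sum_\gamma x^{|\gamma|}\exp\{\lambda\, m_A(\gamma)\},
\end{equation}
where the sum is over self-avoiding paths in $A$ from $a^+$ to $b^+$ and $|\gamma|$ is the number of vertices. Let $\Prob_s$ be the corresponding probability measure. We regard $\gamma$ as a curve from $a$ to $b$. For $\lambda=0$ this is the usual self-avoiding walk. For $\lambda=1$, $x=1/4$, it is the loop-erased random walk (LERW). We write $\Lambda_R$ for the square $[-R,R]^2\cap\Z^2$, marked at the midpoints of two opposite sides.

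We say that $s_n\to(D,a,b)$ {\em at scale} $r_n\to\infty$ if there are conformal maps $f_n:\Disk\to r_n^{-1}D_{A_n}$, taking $-1,1$ to the marked points, that converge locally uniformly to a conformal map $f:\Disk\to D$. Here $a,b$ are the prime ends $f(-1),f(1)$. Suppose also that $s_n'=(A_n',a_n,b_n)$ with $A_n'\subset A_n$, that $f_n^{-1}(r_n^{-1}(A_n\setminus A_n'))$ stays away from $\pm1$, and that $s_n'\to(D',a,b)$, where $D'$ coincides with $D$ near $a$ and $b$. We then call $(s_n,s_n')$ a {\em convergent pair}. Its {\em hull} $K$ is the image of $D\setminus D'$ under a conformal map $(D,a,b)\to(\Half,0,\infty)$. As usual, $\Phi_K:\Half\setminus K\to\Half$ is the conformal map with $\Phi_K(0)=0$ and $\Phi_K(z)\sim z$ at infinity.

\begin{theorem}\label{main}
There is a $\lambda_0>0$ such that the following holds for $|\lambda-1|<\lambda_0$. Define $\kappa\in(0,8/3)$ and $\alpha$ by
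\[
 \frac{(3\kappa-8)(6-\kappa)}{2\kappa}=-2\lambda,\qquad \alpha=\frac{6-\kappa}{2\kappa}.
\]
\begin{itemize}
\item[(i)] There is an $x_c=x_c(\lambda)$ at which $|\log Z(\Lambda_R)|\le C\log R$ for all $R\ge2$. Consequently $Z(\Lambda_R)$ decays exponentially if $x<x_c$ and grows at least exponentially if $x>x_c$.
\item[(ii)] If $x=x_c$ and $s_n\to(D,a,b)$, then under $\Prob_{s_n}$ the curve $f_n^{-1}(\gamma/r_n)$ converges in law to chordal $SLE_\kappa$ in $\Disk$ from $-1$ to $1$, in the uniform metric modulo reparametrization.
\item[(iii)] If $x=x_c$, then $Z(s_n')/Z(s_n)\to\Phi_K'(0)^\alpha$ for every convergent pair with hull $K$.
\end{itemize}
\end{theorem}

If the maps $f_n$ converge uniformly on $\overline\Disk$, then (ii) says that $\gamma/r_n$ converges to $SLE_\kappa$ in $D$. The constant $\lambda_0$ comes from a compactness argument and is not explicit. In particular, we prove nothing about $\lambda=0$.

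The case $\lambda=1$ is the convergence of LERW to $SLE_2$, due to Lawler, Schramm, and Werner \cite{LSW04}. It rests on the fact that $Z$ is then the Green's function of simple random walk. No such formula is known for the other values of $\lambda$ in the theorem. Some different models cover ranges of $\kappa$. Boundaries of loop soup clusters give $8/3<\kappa\le4$ \cite{Lu}, and a recent preprint \cite{OAI} treats random-cluster interfaces, with $4\le\kappa\le6$. The loop-catchers of \cite{Cai} are another generalization of LERW that is built on the loop soup. As far as we know, no model on a fixed lattice has been shown before to converge to $SLE_\kappa$ with $0<\kappa<2$.

The difficulty is that the weight $\exp\{(\lambda-1)m_A(\gamma)\}$ has an effect of the same order at every scale. We turn this weight on gradually, adjusting $x$ as we go, in the spirit of the renormalization flow of \cite{Pol}. The derivative of $\log Z$ is then a sum of one-point functions. Our main estimate says that a local observable with the symmetry of the square lattice, seen from distance $d$, acts as a multiple of $1\{z\in\gamma\}$ up to an error that decays faster than $d^{-2}$. The choice of $x$ cancels the main term, and the error is summable over the plane.

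For LERW we obtain this estimate from Fomin's identity \cite{Fo} with a branch cut, a device due to Kenyon \cite{Ke} and developed in \cite{La,BLV}. We transfer it to nearby models by a compactness argument of the kind used in homogenization \cite{AL}. The same estimate gives conformal invariance. It allows us to remove the extra weight from all small loops, which leaves a bounded perturbation of LERW whose limit can be read off from \cite{LTF}. A conformal map changes only the cutoff between small and large loops. As in the computation of the conformal anomaly \cite{Alv}, this change is again a sum of symmetric local observables, and we show that it has no effect on ratios of partition functions.

The paper is organized as follows. Section \ref{rwsec} collects estimates for simple random walk, and Section \ref{nearsec} studies models that are assumed to be close to LERW. The one-point estimate is stated in Section \ref{onesec}. Given this estimate, we construct the critical point in Section \ref{critsec} and finish the proof of Theorem \ref{main} in Section \ref{confsec}. The last section proves the one-point estimate.

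\section{Random walk in lattice domains}\label{rwsec}

We need estimates that hold uniformly over all lattice domains, including those with corridors of width one. They are of a standard type (compare \cite{Ch}), and we give short proofs. We use the discrete Harnack and Beurling estimates and the basic loop measure identities of \cite{LL} without comment.

Simple random walk is always killed on leaving $A$, and functions on $A$ are extended by zero when we call them harmonic. We write $G_A$ for the Green's function, $d(z)=\dist(z,\Z^2\setminus A)$, and $u_E(z)$ for the probability that the walk from $z$ hits $E$. For $K\subset A$, let $K^+$ be the set of vertices within distance $d(z)/4$ of some $z\in K$.

Let $\psi:D_A\to\Half$ be a conformal map that sends a marked point to $\infty$. Since $D_A$ is a union of unit squares, the distortion theorems give three facts. Adjacent vertices are at bounded hyperbolic distance. The square centered at $z$ is mapped to within $C\im\psi(z)$ of $\psi(z)$, unless the pole is on its boundary. A hyperbolic geodesic between two vertices is within bounded hyperbolic distance of a lattice path joining them. For $\chi:A\to[0,1]$ we write
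\[
 \en(\chi;v)=\sum_{z,z'\in A,\ |z-z'|=1}(\chi(z)-\chi(z'))^2\,v(z).
\]
If $\chi$ is a function of $\log|\psi|$ that changes linearly between $0$ and $1$ over an interval of length $k\ge1$, then $\en(\chi;1)\le C/k$. This follows from the conformal invariance of the Dirichlet integral.

\begin{lemma}\label{hardy}
Let $1<p\le2$, and let $u\ge0$ be harmonic wherever $\chi\ne0$. Then
\[ \sum_{z\in A}d(z)^{-2}\chi(z)^2u(z)^p\le C_p\,\en(\chi;u^p). \]
\end{lemma}

\begin{proof}
Summation by parts against $\chi^2u^{p-1}$ gives Caccioppoli's inequality: the Dirichlet energy of $v=\chi u^{p/2}$ on $\Z^2$ is at most $C_p\en(\chi;u^p)$. Triangulate the faces of $\Z^2$, using a diagonal with both ends outside $A$ whenever there is one. The piecewise linear extension of $v$ vanishes on a connected unbounded set containing $\Z^2\setminus A$. Now apply Hardy's inequality for simply connected domains \cite{An}, which states that $\int v^2/\dist(\cdot,\partial D)^2\le16\int|\nabla v|^2$.
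\end{proof}

Let $V_\rho=\{z\in A:|\psi(z)|<\rho\}$ and $\pi_\rho=u_{A\setminus V_\rho}$. Let $o_\rho$ be the vertex hyperbolically closest to $\psi^{-1}(i\rho)$. It is at bounded hyperbolic distance from that point if $V_\rho\neq\emptyset$ and $V_{2\rho}\ne A$.

\begin{lemma}\label{bhp}
\begin{itemize}
\item[(a)] $\pi_{M\rho}\le CM^{-c}$ on $V_\rho$.
\item[(b)] If $u\ge0$ is harmonic on $V_{C\rho}$, then $u\le Cu(o_\rho)$ on $V_\rho$, and $u\asymp u(o_\rho)\,\pi_\rho$ on $V_{\rho/2}$.
\item[(c)] If $u,v>0$ are harmonic on $V_{M\rho}$ and $M\ge C$, then $u/v$ is constant on $V_\rho$ up to a factor $1+O(M^{-c})$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Lemma \ref{hardy} with a logarithmic cutoff and the Harnack inequality give $\pi_{M\rho}^2\le C/\log M$ on $V_\rho$. Fix a large $M$ and iterate.

(b) Let $\rho=1$, $u(o_1)=1$, and $y=\im\psi$. The Harnack inequality along geodesics gives $cy^C\le u\le Cy^{-C}$ on $V_3$. By (a), applied to translates of $\psi$, each $z\in V_2$ has a vertex $z'$ with $|\psi(z')-\psi(z)|\le Cy(z)$ and $u(z')\ge2u(z)$. Since $y(z)\le Cu(z)^{-1/C}$, a large value of $u$ in $V_1$ would produce an infinite sequence of distinct vertices in $V_2$. This is impossible, and both upper bounds follow.

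For the lower bound, take radii $\rho_k\in(1/2,1)$ with $\rho_k-\rho_{k+1}=ck^{-2}$. Let $M_k$ be the maximum of $\pi_1/u$ on $V_{\rho_k}\cap\{y\ge2^{-k}\}$. Start the walk in $V_{\rho_{k+1}}$ at height at least $2^{-k-1}$, and stop it when it leaves $V_{\rho_k}$ or reaches height $2^{-k}$. By (a), the probability that it stops outside $V_{\rho_k}$ is at most $C\exp\{-c2^k/k^2\}$. Hence $M_{k+1}\le M_k+C2^{Ck}\exp\{-c2^k/k^2\}$, and $M_k$ is bounded.

(c) If $c_1\le u/v\le c_2$ on $V_{C\rho}$, apply (b) to $u-c_1v$, $c_2v-u$, and $v$. This reduces the oscillation by a fixed factor. Now iterate.
\end{proof}

Given a state, let $\varphi$ map $D_A$ conformally onto the strip $\{0<\im w<\pi\}$, with $a,b$ going to $-\infty,+\infty$. It is unique up to a real translation. Let $t(z)=\re\varphi(z)$, and let $y(z)$ be the distance from $\varphi(z)$ to the boundary of the strip. Let $S^+(z)$ and $S^-(z)$ be the probabilities that the walk from $z$ exits through the upper and the lower closed boundary arc, and put $S=\min\{S^+,S^-\}$. Lemma \ref{bhp}(a) and the Harnack inequality give the first of the estimates
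\begin{equation}\label{window}
 c\,y^C\le S\le C\,y^c,\qquad \sum_{k\le t(z)\le k+1}d(z)^{-2}S(z)^{5/4}\le C .
\end{equation}
For the second, cover the two horizontal sides of the rectangle by small half-disks and apply Lemma \ref{hardy} to $S^\pm$ in each. The rest of the rectangle has bounded hyperbolic area.

We call $E\subset A$ {\em anchored} if each of its components is adjacent to $\Z^2\setminus A$. We write $m_A(E,K)$ for the mass of the loops in $A$ that meet both $E$ and $K$.

\begin{lemma}\label{loops}
Let $E$ be anchored.
\begin{itemize}
\item[(a)] The loops in $A$ that are rooted at $z$, reach distance $R\ge1$ from $z$, and meet $E$ have mass at most $C\min\{R,d(z)\}^{-2}u_E(z)^2$.
\item[(b)] $1\{E\cap K\ne\emptyset\}+\min\{1,m_A(E,K)\}\le C\sum_{z\in K^+}d(z)^{-2}u_E(z)^2$.
\end{itemize}
\end{lemma}

\begin{proof}
If $E$ comes within $d(z)/2$ of $z$, then $u_E\ge c$ on $\{z\}^+$. In this case (a) is the usual bound in $\Z^2$, and (b) is trivial if $z\in K$. So assume that this does not happen. Then $G_A(z,e)\le Cu_E(z)$ for $e\in E$, because a walk that comes within $d(e)/100$ of $e$ has a positive chance of hitting $E$.

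For (a), bound $1/|\ell|$ by the reciprocal of the time needed to reach distance $d(z)/4$. This has mean $O(d(z)^{-2})$, and the rest of the loop has weight at most $Cu_E(z)\max_{e\in E}G_A(e,z)$.

For (b), let $Q$ be the disk of radius $d(z)/10$ about $z\in K$. Then $m_A(E,Q)=\sum_k\operatorname{tr}(P^k)/k$, where $P$ is the transition kernel for going from $Q$ to $E$ and back to $Q$. By the Harnack inequality $P(v,v')\le CP(z,v')$, and $\sum_{v'}P(z,v')\le Cu_E(z)^2$. Hence $\min\{1,m_A(E,Q)\}\le Cu_E(z)^2$. Sum over a Vitali cover of $K$.
\end{proof}

Together with Lemmas \ref{hardy} and \ref{bhp}(a), this gives
\begin{equation}\label{longloops}
 m_A(\{t\le0\},\{t\ge n\})\le Ce^{-cn},\qquad n\ge C.
\end{equation}

\begin{lemma}\label{conv}
Suppose $s_n\to(D,a,b)$ and $z_n/r_n\to z\in D$. Write $G=G_{A_n}$.
\begin{itemize}
\item[(a)] $G(\cdot,a_n^+)/G(z_n,a_n^+)$ converges to the normalized Poisson kernel, and
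\[ G(z_n,a_n^+)\,G(z_n,b_n^+)/G(a_n^+,b_n^+)\to c\sin^2(\im\varphi(z)). \]
For a convergent pair, $G_{A_n'}(a_n^+,b_n^+)/G(a_n^+,b_n^+)\to\Phi_K'(0)$.
\item[(b)] If $E_n,E_n'$ are anchored and their images in $\overline\Disk$ converge in the Hausdorff metric to disjoint sets, then $m_{A_n}(E_n,E_n')$ converges to the Brownian loop measure of the loops in $\Disk$ that meet both limits.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{bhp}(c), the ratios in (a) change little if $a_n^+,b_n^+$ are replaced by macroscopic interior points close to $a,b$. So (a) follows from the convergence of the Green's function in the interior.

In (b), every vertex is conformally far from one of the two sets. Lemmas \ref{loops}(b), \ref{hardy}, and \ref{bhp}(a) then show that the loops leaving a large compact subset of $D$ contribute little. For the other loops we use \cite[Theorem 1.1]{LTF}. It couples the two rooted loop soups so that, with probability tending to one, the macroscopic loops in a bounded region are paired, with durations and trajectories differing by $o(1)$. Almost every Brownian loop that meets a given continuum makes arbitrarily small circuits around a meeting point. Hence the indicators of meeting converge.
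\end{proof}

\section{Models close to the loop-erased walk}\label{nearsec}

For a bounded function $g$ on the positive integers, let $m_A(E;g)$ and $m_A(E,K;g)$ be the loop masses with each loop weighted by $g(|\ell|)$. A {\em model} is a pair $(x,\theta)$, where $\theta$ is such a function with supremum norm $\|\theta\|\le1/2$. It is defined by (\ref{Z}) with $\lambda m_A(\gamma)$ replaced by $m_A(\gamma;1+\theta)$. A superscript $0$ refers to the LERW $(1/4,0)$, for which $Z^0(s)=G_A(a^+,b^+)/4$.

Every model is invariant under lattice symmetries and under reversal of the path. It also has the domain Markov property: given an initial and a final segment of $\gamma$, the rest has the law $\Prob_{s'}$, where $s'$ is the state that remains. If $s'=(A',a,b)$ with $A'\subset A$, then
\begin{equation}\label{restr}
 q(s,s'):=\frac{Z(s')}{Z(s)}=\E_s\big[1\{\gamma\subset A'\}\,e^{-m_A(\gamma,A\setminus A';1+\theta)}\big],
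 \qquad \Prob_s\ge q(s,s')\,\Prob_{s'}.
\end{equation}
Attach to $\gamma$ the loops that meet it in an independent loop soup in $A$ of intensity $1+\theta$. Let $\hit(s,K)$ be the probability that the resulting set meets $K$. If $A'$ contains the component of $a^+$ in $A\setminus K$, then $1-q(s,s')\le\hit(s,K)$. The smallest lattice domain with this property is that component with its holes filled, and we say that it is obtained by {\em deleting} $K$.

Let $W_n$ be the set of vertices whose squares meet $\{\re\varphi<n\}$. It is connected and contains $a^+$. We say that $s'=(A',a,b')$ {\em agrees with $s$ up to $n$} if $W_n\subset A'$, each vertex of $W_n$ has the same neighbors in $A'$ as in $A$, and $b^+,b'^+\notin W_n$. By Schwarz reflection and the distortion theorem, the coordinates $t$ of the two states then differ on $\{t<n-1\}$ by a constant plus $O(1)$.

Suppose that $t(a^+)\le0$, and let $\eta$ be a possible initial segment of $\gamma$, stopped on leaving $W_0$. Put
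\[ Q(s,s',\eta)=\Prob_{s'}\{\gamma\mbox{ begins with }\eta\}\,/\,\Prob_s\{\gamma\mbox{ begins with }\eta\}. \]
For LERW, $Q^0\to1$ uniformly as $n\to\infty$. Indeed, $Q^0$ is the product of $\exp\{m_{A'}(\eta)-m_A(\eta)\}$, which is controlled by (\ref{longloops}), and two ratios of Green's functions, taken at $a^+$ and at the tip of $\eta$. By Lemma \ref{bhp}(c) both ratios can be taken instead at a central vertex with $t\approx n/2$. There, by Lemma \ref{bhp}(a) and (b), removing $\eta$ changes the Green's functions by a factor $1+O(e^{-cn})$.

We fix a large $n_0$ such that $|Q^0-1|\le1/10$ for $n=n_0$. We also fix a small $\rho_0$ such that the squares of the vertices in $V_{\rho_0}$ are mapped into $\{|w|<1/2\}$ whenever $\psi(a)=\pm1$, $\psi(b)=\infty$. A model satisfies $\Hyp(\epsilon,N)$ if $|x-1/4|\le\epsilon$, $\|\theta\|\le\epsilon$, and the following hold for all states of diameter at most $N$.
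\begin{itemize}
\item[(H1)] If $\psi(a)=\pm1$, $\psi(b)=\infty$, $A'\subset A$, and $A\setminus A'\subset V_{\rho_0}$, then $|\log(q/q^0)|\le\epsilon$.
\item[(H2)] If $s'$ agrees with $s$ up to $n_0$, then $|\log(Q/Q^0)|\le\epsilon$ for all $\eta$.
\end{itemize}
From Lemma \ref{twoarm} through Lemma \ref{stable} we assume $\Hyp(\epsilon_1,N)$, where $\epsilon_1$ is a small absolute constant. Whenever such a hypothesis is in force, all states have diameter at most $N$, and the constants depend neither on $N$ nor on the model.

\begin{lemma}\label{twoarm}
$\E_s[u_\gamma(z)^2]\le C\,S(z)^{3/2}$.
\end{lemma}

\begin{proof}
Let $M$ be large and suppose that $S^+(z)\le\sigma\le c/M$. We first find a set $K$ with
\begin{equation}\label{onestep}
 u_{A\setminus K}(z)\le M\sigma,\qquad \Prob_s\{\gamma\cap K\ne\emptyset\}\le CM^{-2}+\epsilon_1 .
\end{equation}
By (\ref{window}), $z$ is conformally close to the lower arc. Choose $\psi$ as in (H1) with $\psi(z)$ imaginary, and fix a constant $\rho_1$ much smaller than $\rho_0$. Lemma \ref{bhp}(b) gives $\pi_{\rho_1}(z)\le C\sigma$. Let $\rho$ be the smallest number of the form $2^{-k}\rho_1$ with $\pi_\rho(z)\le M\sigma$. Then $S^+(o_\rho)\le C/M$. If $z\in V_{\rho/4}$, this follows from Lemma \ref{bhp}(b) and $\pi_{\rho/2}(z)>M\sigma$; otherwise it follows from the Harnack inequality.

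Let $K\subset V_{C\rho}$ consist of the vertices whose squares meet $\{|\psi|<\rho\}$. Put $Y(v)=G_A(a^+,v)G_A(v,b^+)/G_A(a^+,b^+)$. The walk from $a$ conditioned to exit at $b$ hits $\{v\}^+$ with probability comparable to $Y(v)$. In particular $Y\le C$, and Lemma \ref{bhp}(b) gives $Y\le C(S^+)^2$ on $K^+$. By Lemma \ref{hardy}, this walk hits $K$ with probability at most
\[ C\sum_{v\in K^+}d(v)^{-2}S^+(v)^2\le C\,S^+(o_\rho)^2\le CM^{-2}. \]
Now (\ref{onestep}) follows from (H1) and (\ref{restr}).

Stop $\gamma$ just before it enters $K$. The walk from $z$ hits the explored segment with probability at most $M\sigma$. Hence in the remaining state either $z$ has been cut off or $S^+(z)\le2M\sigma$. Choose $M$ and $\epsilon_1$ so that $CM^{-2}+\epsilon_1\le(2M)^{-3/2}$, and iterate. We obtain $\Prob_s\{u_\gamma(z)>v\,S^+(z)\}\le Cv^{-3/2}$ for all $v\geq1$. The same holds for $S^-$. Since $u_\gamma\le1$, the lemma follows by integration.
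\end{proof}

\begin{corollary}\label{hitcor}
$\hit(s,K)\le C\sum_{z\in K^+}d(z)^{-2}S(z)^{3/2}$. If $T\subset A$ is connected and contains $a^+,b^+$, and if $\chi=0$ on $T$ and $\chi=1$ on $K^+$, then $\hit(s,K)\le C\,\en(\chi;u_T^{3/2})$.
\end{corollary}

\begin{proof}
The first bound follows from Lemmas \ref{loops}(b) and \ref{twoarm}. A component of $A\setminus T$ touches at most one of the two arcs, so $S\le u_T$. Now use Lemma \ref{hardy}.
\end{proof}

By (\ref{window}), for a small constant $c$ the path avoids $\{|t|\le1,\ y<c\}$ with probability at least $1/2$. So in a large square $\Lambda_R$,
\begin{equation}\label{bulk}
 \Prob\{\gamma\mbox{ has a subpath of diameter at least $cR$ on which }d\ge cR\}\ge1/2.
\end{equation}
Averaging over $z$ shows that for $1\le r\le R$ there is a $z$ with
\begin{equation}\label{lower}
 d(z)\ge cR,\qquad \Prob_{\Lambda_R}\{\dist(z,\gamma)<r\}\ge c\,r/R.
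\end{equation}

\begin{lemma}\label{mixing}
Suppose $t(a^+)\le0$ and $s'$ agrees with $s$ up to $n$. Then $\Prob_s$ and $\Prob_{s'}$ can be coupled so that, except with probability $C_kn^{-k}$ for every $k$, the paths coincide until they leave $W_{n/2}$ and do not return to $W_0$ afterwards.
\end{lemma}

\begin{proof}
Stop the path on first entering the set $T$ of vertices whose squares reach beyond a given crosscut $\{\re\varphi=v\}$. Corollary \ref{hitcor}, applied in the remaining state, and Lemma \ref{bhp}(a) show that it later visits $W_{v-j}$ with probability at most $Ce^{-cj}$.

Let $\Delta(n)$ be the largest total variation distance between the laws of $\gamma$, stopped on leaving $W_0$, for two states that agree with a common $s$ up to $n$. By (H2), $\Delta(n)\le1/2$ for $n\ge n_0$. It suffices to show that $\Delta$ decays faster than any power.

Let $0\le h\le1$ be a function of the stopped path. Explore $\gamma$ backwards from its end until it enters $W_{n/2}$, and let $Y$ be the remaining state. Let $\tilde Y$ be obtained from $Y$ by deleting the complement of $W_{0.8n}$. Corollary \ref{hitcor} with $T=W_{n/2}$ gives $|\E_Yh-\E_{\tilde Y}h|\le Ce^{-cn}$. Every possible $\tilde Y$ agrees with $s$ up to $n/3$, so the values of $\E_{\tilde Y}h$ lie in an interval of length $\Delta(n/3)$. Except with probability $Ce^{-cn}$, the state $\tilde Y$ is determined by the path stopped on leaving $W_{0.95n}$. Therefore
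\[ \Delta(n)\le\Delta(n/3)\,\Delta(n/20)+Ce^{-cn}. \]
This shows first that $\Delta(n)\to0$. Then $\Delta(n/20)\le3^{-k-1}$ for large $n$, which gives $\Delta(n)=O(n^{-k})$.
\end{proof}

In the next lemma, the model and $N$ may depend on $n$.

\begin{lemma}\label{stable}
Suppose $s_n$ and $\tilde s_n$ have the same limit $(D,a,b)$ at the same scale $r_n$.
\begin{itemize}
\item[(a)] For each compact $E\subset D$, the paths can be coupled so that, with probability tending to one, they coincide between their first and last visits to $r_nE$.
\item[(b)] If $(s_n,s_n')$ and $(\tilde s_n,\tilde s_n')$ are convergent pairs with the same limits, then $q(s_n,s_n')-q(\tilde s_n,\tilde s_n')\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\varphi$ be a strip map of $D$. Let $\Omega_n$ be a lattice approximation of
\[ r_n\,\varphi^{-1}\{|\re w|<M,\ \eta<\im w<\pi-\eta\}, \]
marked at the midpoints of the two ends. For large $n$ it lies in both domains. We change $s_n$ into $\Omega_n$ in three moves. First delete the vertices outside $\Omega_n$ with $|t|<M-1$. By Corollary \ref{hitcor} and (\ref{window}), this changes the law of the path and its attached loops by $O(M\eta^c)$. Next delete the vertices outside $\Omega_n$ with $t>0$, and move $b$ to the marked point of $\Omega_n$. Finally do the same at the other end.

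In the last two moves, Lemma \ref{mixing} couples the paths on $\{|t|<M/3\}$ with error $O(1/M)$. Since $\tilde s_n$ can be changed into the same $\Omega_n$, this proves (a).

By (\ref{restr}) and (\ref{longloops}), the same couplings show that $q(s_n,s_n')$ is close to $q(\Omega_n,\Omega_n\cap A_n')$. Here and below we keep the component that contains the marked points. The set $\Omega_n\cap A_n'\setminus\tilde A_n'$ lies in a bounded range of $t$, and it eventually misses each compact subset of $D'$. By Corollary \ref{hitcor}, deleting it changes the ratio by $o(1)$. The result is symmetric in the two pairs, which proves (b).
\end{proof}

The next lemma identifies the limiting curve from the partition functions. It combines the restriction martingale of \cite{LSW03} with the method of \cite{LSW04}.

\begin{lemma}\label{ident}
Consider models with $\theta_n\to\lambda-1$ uniformly, and let $s_n\to(D,a,b)$ at scale $r_n$. Let $\alpha>0$. Suppose that $q\to\Phi_K'(0)^\alpha$ along every subsequence and for every convergent pair of subdomains of $A_n$, at scale $r_n$, of the form in (H1). Then $\lambda,\alpha$, and $\kappa=6/(2\alpha+1)$ are related as in Theorem \ref{main}, and $\gamma$ converges to $SLE_\kappa$.
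\end{lemma}

\begin{proof}
Map $D_{A_n}$ to $(\Half,0,\infty)$. Let $U_\tau$ be the Loewner driving function of $\gamma$ and $g_\tau$ the Loewner maps. Condition on the path up to a step at which $\tau$ and $|U_\tau|$ are bounded by a fixed constant. Run it further until $\Delta\tau\ge h^2$ or $|\Delta U|\ge h$. The overshoot is $o(1)$ by the Beurling estimate.

Let $K$ be a half-disk of radius less than $\rho_0/2$ centered at $1$ or $-1$. Let $K_n$ be the set of vertices whose squares meet the preimage of $K$ under $g_\tau-U_\tau$. By (\ref{restr}), the ratio $q$ for deleting $K_n$ from the current state, multiplied by $\exp\{-m(\mbox{new segment},K_n;1+\theta_n)\}$, is a martingale.

The states that occur are precompact at scale $r_n$. Hence the hypothesis and Lemma \ref{conv}(b) show that this martingale is uniformly within $o(1)$ of
\[ \Phi_\tau'(U_\tau)^\alpha\exp\Big\{\frac\lambda3\int{\mathfrak S}\Phi_v(U_v)\,dv\Big\}. \]
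Here $\Phi_\tau$ removes the current image of the hull and $\mathfrak S$ is the Schwarzian derivative; see \cite{LSW03,LW}. By \cite[Section 5]{LSW03}, $\partial_\tau\Phi'=\Phi''^2/(2\Phi')-\frac43\Phi'''$ at $U_\tau$. Write $\nu=\Phi_K''(0)/\Phi_K'(0)$. Taylor expansion gives, for large $n$,
\[
 \alpha\nu\,\E[\Delta U]+\alpha\nu^2\,\E\Big[\frac{2\alpha+1}4(\Delta U)^2-\frac32\Delta\tau\Big]
 +{\mathfrak S}\Phi_K(0)\,\E\Big[\frac\alpha2(\Delta U)^2+\frac{\lambda-4\alpha}3\Delta\tau\Big]=O(h^3).
\]
Reflecting $K$ changes only the sign of $\nu$. For a half-disk of small radius $\rho$ we have $|\nu|\sim2\rho^2$ and ${\mathfrak S}\Phi_K(0)\sim-6\rho^2$. Using two radii, we see that each of the three expectations is $O(h^3)$.

Since $(\Delta U)^2+\Delta\tau\ge h^2$, the last two estimates are compatible only if $\lambda=\alpha(8\alpha-5)/(2\alpha+1)$. This is the stated relation. The estimates $\E[\Delta U]=O(h^3)$ and $\E[(\Delta U)^2-\kappa\Delta\tau]=O(h^3)$ imply, by the Skorokhod embedding argument of \cite[Section 3.3]{LSW04}, that $U$ converges to $\sqrt\kappa$ times a Brownian motion. The same holds for the reversed path. For $\kappa\le4$, convergence of the driving functions in both directions implies uniform convergence of the curves \cite[Corollary 1.8]{SS}.
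\end{proof}

By (H1) and Lemma \ref{conv}(a), we have the following special case.

\begin{corollary}\label{sle2}
If the models satisfy $\Hyp(\epsilon_n,N_n)$ with $\epsilon_n\to0$, and $s_n\to(D,a,b)$, then $\gamma$ converges to $SLE_2$.
\end{corollary}

\section{The one-point estimate}\label{onesec}

Let $R_j=L^j$ and $B_j=\{z\in\Z^2:|z|<R_j\}$, where the integer $L$ will be fixed in Lemma \ref{memory}. Let $\delta=1/20$. We fix a largest scale $J$ and put $N=4R_J$. Write $m_A^z(\gamma;g)$ for the part of $m_A(\gamma;g)$ that comes from loops rooted at $z$. For a given model, define the linear functional $\beta(g)$ by
\[ \E_{\Lambda_{R_J}}\big[\beta(g)\,1\{0\in\gamma\}+m^0_{B_J}(\gamma;g)\big]=0, \]
where $m^0$ counts the loops rooted at the origin. Put
\[ F(s,z;g)=\E_s\big[\beta(g)\,1\{z\in\gamma\}+m_A^z(\gamma;g)\big], \]
which is zero for $z\notin A$. If $\theta$ is varied in the direction $g$ and $\log x$ at rate $\beta(g)$, then the derivative of $\log Z(s)$ is $\sum_zF(s,z;g)$.

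\begin{theorem}\label{onepoint}
There are $\epsilon_*\in(0,\epsilon_1]$, $J_0$, and $C$ such that the following hold if $J\ge J_0$, the model satisfies $\Hyp(\epsilon_*,N)$, and $\|g\|\le1$.
\begin{itemize}
\item[(a)] $|F(s,z;g)|\le C\,d(z)^{-2}S(z)^{3/2}$. The factor $S(z)^{3/2}$ can be replaced by $(r/d(z))^\delta$ if $g$ vanishes above $r^2$, and by $(d(z)/r)^\delta$ if $g$ vanishes below $r^2$.
\item[(b)] If $s'$ agrees with $s$ up to $0$, then for $k\ge k_0$,
\[ \sum_{t(z)\le-k}|F(s,z;g)-F(s',z;g)|\le C/k . \]
\end{itemize}
\end{theorem}

The constant $k_0$ comes only from the distortion estimates, so we may assume that $n_0$ is much larger than $k_0$. The proof is given in Section \ref{proofsec}.

\section{Constructing the critical point}\label{critsec}

Fix $J\ge J_0$. A piecewise smooth path of models $(x_v,\theta_v)$ is {\em admissible} if it starts at $(1/4,0)$ and $\frac{d}{dv}\log x_v=\beta(\dot\theta_v)$, where $\beta$ is computed in the current model. Its {\em length} is $\int\|\dot\theta_v\|\,dv$. Along such a path,
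\begin{equation}\label{flow}
 \frac d{dv}\log Z(s)=\sum_zF(s,z;\dot\theta_v).
\end{equation}

\begin{proposition}\label{boot}
There is an $\epsilon_0>0$, independent of $J$, such that every model on an admissible path of length at most $\epsilon_0$ satisfies $\Hyp(\epsilon_*/2,N)$. Moreover, $|\log Z(\Lambda_R)|\le C\log R$ for $2\le R\le R_J$.
\end{proposition}

\begin{proof}
Up to translation, the hypothesis involves finitely many quantities. They are continuous in $v$ and vanish at the start. So it suffices to show that their derivatives are $O(\|\dot\theta\|)$ as long as $\Hyp(\epsilon_*,N)$ holds. For $x$ this is Theorem \ref{onepoint}(a) with $A$ a single vertex.

In (H1), normalize $t$ so that the removed set is near $t=0$. Then $s'$ agrees with $s$ up to $-C$, and the same is true of the reversed states. Theorem \ref{onepoint}(b) bounds the sum of $|F(s,z)-F(s',z)|$ outside a bounded range of $t$. The remaining vertices lie in a bounded range of the strip coordinate of either state. There we use Theorem \ref{onepoint}(a) and (\ref{window}).

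In (H2), let $s_\eta,s_\eta'$ be the states that remain after $\eta$. Then
\[ \log Q=m_{A'}(\eta;1+\theta)-m_A(\eta;1+\theta)+\log\frac{Z(s'_\eta)\,Z(s)}{Z(s_\eta)\,Z(s')}. \]
The loop terms are handled by (\ref{longloops}). In the derivative of the last term, for the vertices with $t(z)\le n_0/2$ we pair $s$ with $s'$ and $s_\eta$ with $s'_\eta$. For the other vertices we pair $s$ with $s_\eta$ and $s'$ with $s'_\eta$. The first two pairs agree from the initial end to well beyond the crosscut $\{\re\varphi=n_0/2\}$. The last two agree from the final end to well beyond the same crosscut. Theorem \ref{onepoint}(b) bounds all four sums.

Finally, the values of $t$ on $\Lambda_R$ lie in an interval of length $O(\log R)$, and $Z^0(\Lambda_R)\asymp R^{-2}$. The last claim follows from (\ref{flow}), Theorem \ref{onepoint}(a), and (\ref{window}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
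Take $\theta_v=v(\lambda-1)$, $0\le v\le1$. The differential equation for $x_v$ has smooth coefficients, and by the proposition its solution exists up to $v=1$. Let $x_c$ be a subsequential limit of $x_1$ as $J\to\infty$. The model $(x_c,\lambda-1)$ satisfies $\Hyp(\epsilon_*,\infty)$ and $|\log Z(\Lambda_R)|\le C\log R$ for all $R\geq2$. Every path in $\Lambda_R$ has more than $2R$ vertices, which gives the statements about $x\ne x_c$.
\end{proof}

Only one value of $x$ can satisfy these bounds. Hence for any admissible paths of length at most $\epsilon_0$ that end at $\theta\equiv\lambda-1$, the final value of $x$ tends to $x_c$ as $J\to\infty$.

\section{Conformal invariance}\label{confsec}

We will now reach the critical model along a different path. Let $\vartheta_0$ be a smooth nondecreasing function that is $0$ on $[0,1]$ and $1$ on $[2,\infty)$, and let $\vartheta_1=\vartheta_0'$. For a function $\vartheta$ we write $\vartheta^{[r]}(k)=\vartheta(k/(2r^2))$. The factor $2$ appears because a loop of $k$ steps corresponds to a Brownian loop of duration $k/2$.

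\begin{lemma}\label{counter}
Assume $\Hyp(\epsilon_*,N)$, with $r$ and $N/r$ large. Then $\beta(\vartheta_1^{[r]})<0$, and $|\beta(g)|\le C\|g\|\,|\beta(\vartheta_1^{[r]})|$ for every $g$ that vanishes below $r^2$.
\end{lemma}

\begin{proof}
Take $R\approx Mr$ and $z\in\Lambda_R$ as in (\ref{lower}). Then $\E[m_A^z(\gamma;\vartheta_1^{[r]})]\ge cM^{-1}r^{-2}$, while $|F(\Lambda_R,z;\vartheta_1^{[r]})|\le CM^{-2}r^{-2}$. For a large fixed $M$ this gives $-\beta(\vartheta_1^{[r]})\Prob\{z\in\gamma\}\ge cr^{-2}$. On the other hand, $|m_A^z(\gamma;g)|\le C\|g\|r^{-2}$, so $|\beta(g)|\,\Prob\{z\in\gamma\}\le C\|g\|r^{-2}$.
\end{proof}

By the lemma, we can solve $\beta(\dot\theta_v)=0$ for a path of the form
\begin{equation}\label{cutpath}
 x_v=1/4,\qquad\theta_v=\big(v(\lambda-1)\vartheta_0+\mu(v)\vartheta_1\big)^{[r]},\qquad0\le v\le1,
\end{equation}
with $\mu(0)=0$ and $|\mu'|\le C|\lambda-1|$. We call its endpoint the {\em cutoff model}. We continue the path admissibly by moving $\theta$ linearly to the constant $\lambda-1$. On this second part, $\dot\theta$ vanishes above $4r^2$. The total length is $O(|\lambda-1|)$, and we choose $\lambda_0$ so that it is at most $\epsilon_0$.

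\begin{proposition}\label{confinv}
At $x=x_c$, two convergent pairs with the same scale $r_n$ and the same hull have ratios $q$ that differ by $o(1)$.
\end{proposition}

\begin{proof}
By Lemma \ref{stable}(b) we are free to choose the lattice approximations. We may also replace $f(w)$ by $f(\rho w)$ and let $\rho\to1$ slowly. It therefore suffices to compare $(\Disk,\Disk')$ with $(f(\Disk),f(\Disk'))$, where $\Disk'\subset\Disk$ and $f$ is conformal in a neighborhood of $\overline\Disk$. We approximate all domains from the inside.

Join the identity to $f$ by a smooth family $f_v$, $0\le v\le1$, of such maps. For example, one can use similarities and the maps $(f(vw)-f(0))/v$. Let $(s_{n,v},s'_{n,v})$ approximate $(f_v(\Disk),f_v(\Disk'))$.

{\em Step 1: removing the small loops.} Fix $\varrho>0$ and let $r=\varrho r_n$. Choose $J=J_n$ so large that $R_J/r_n\to\infty$ and that the path above ends within $r_n^{-3}$ of $x_c$. This last difference is negligible in domains with $O(r_n^2)$ vertices. If $\|g\|\le1$ and $g$ vanishes above $4r^2$, then for large $n$ and every model on the path,
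\begin{equation}\label{small}
 \sum_z|F(s_{n,v},z;g)-F(s'_{n,v},z;g)|\le\varepsilon(\varrho),
\end{equation}
where $\varepsilon(\varrho)\to0$ as $\varrho\to0$, uniformly in $v$. Indeed, the vertices with $|t|>k$ contribute $O(1/k)$ by Theorem \ref{onepoint}(b). For the others, Theorem \ref{onepoint}(a) gives, in each of the two states,
\[ |F|\le C\,d^{-2}S^{5/4}\min\{S^{1/4},(\varrho r_n/d)^{\delta/6}\}. \]
On $\{|t|\le k\}$ the minimum tends to zero uniformly with $\varrho$, because $S$ is small where $d/r_n$ is small. Now use (\ref{window}).

By (\ref{flow}) and (\ref{small}), the values of $\log q$ in the critical model and in the cutoff model differ by $O(\varepsilon(\varrho))+o(1)$.

{\em Step 2: the limit of the cutoff model.} Given any subsequence, pass to a further one along which $\mu(1)$ converges to some $\mu$, and put $\vartheta=(\lambda-1)\vartheta_0+\mu\vartheta_1$. For a bounded marked domain $U$, let
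\[
 {\cal Z}(U)=\E\Big[\exp\int\vartheta(t_\ell/\varrho^2)\,1\{\ell\subset U,\ \ell\cap\gamma\ne\emptyset\}\,d\ell\Big].
\]
Here $\gamma$ is $SLE_2$ in $U$, $d\ell$ is the Brownian loop measure, and $t_\ell$ is the duration of $\ell$. The cutoff model is LERW weighted by the discrete version of this exponential, which is bounded uniformly in $n$. Corollary \ref{sle2} and the coupling used in Lemma \ref{conv}(b) give $Z/Z^0\to{\cal Z}(U)$. Thus the ratio $q$ of the cutoff model converges to $\Phi_K'(0)\,{\cal Z}(f_v(\Disk'))/{\cal Z}(f_v(\Disk))$.

Both $SLE_2$ and the unrooted loop measure are conformally invariant. So ${\cal Z}(f_v(U))$ depends on $v$ only through the durations $\int|f_v'(\ell(u))|^2du$ of the image loops. The logarithmic derivative of such a duration is the time average, along the image loop, of the bounded function $k_v=(\partial_v\log|f_v'|^2)\circ f_v^{-1}$. Under the rooted loop measure the root is uniform in time, so we can replace the average by the value at the root. Returning to the lattice, we obtain
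\begin{equation}\label{ward}
 \frac d{dv}\log{\cal Z}(f_v(U))=\lim_{n\to\infty}\sum_zk_v(z/r_n)\,\E[m_A^z(\gamma;g_n)],
 \qquad g_n=(u\vartheta'(u))^{[r]}.
\end{equation}
The expectation is for the cutoff model in the approximation $A$ of $f_v(U)$.

The numbers $\tau_n=\beta(g_n)/\beta(\vartheta_1^{[r]})$ do not depend on $U$, and they are bounded by Lemma \ref{counter}. We may assume that $\tau_n\to\tau$. Since $\beta(g_n-\tau_n\vartheta_1^{[r]})=0$,
\begin{equation}\label{split}
 \E_s[m_A^z(\gamma;g_n)]=F(s,z;g_n-\tau_n\vartheta_1^{[r]})+\tau_n\,\E_s[m_A^z(\gamma;\vartheta_1^{[r]})].
\end{equation}

{\em Step 3: $\tau=0$.} Apply (\ref{ward}) to the squares $U_v$ of side $\varrho e^v$, $v\ge0$, for which $k_v=2$. In the lattice approximation of $U_v$, only $O(1+v)$ unit intervals of $t$ contain a vertex with $d\ge r$. Over the remaining intervals, the largest value of $d/r$ decreases geometrically. Theorem \ref{onepoint}(a) and (\ref{window}) therefore give $\sum_z|F(s,z;g)|\le C\|g\|(1+v)$ if $g$ vanishes below $r^2$.

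Integrating (\ref{flow}) along (\ref{cutpath}) now shows that $|\log{\cal Z}(U_v)|\le C(1+v)$. On the other hand, (\ref{ward}) and (\ref{split}) give
\[ \frac d{dv}\log{\cal Z}(U_v)=2\tau\lim_{n\to\infty}\E[m_A(\gamma;\vartheta_1^{[r]})]+O(1+v). \]
By (\ref{bulk}), the limit is at least $ce^v$ for large $v$. Hence $\tau=0$.

{\em Step 4.} Subtract (\ref{ward}) for $U=\Disk$ from (\ref{ward}) for $U=\Disk'$. By (\ref{split}) and (\ref{small}), the difference is $O(\varepsilon(\varrho))$. Integrating in $v$ and using Step 1, we see that the critical values of $\log q$ at $v=0$ and $v=1$ differ by $O(\varepsilon(\varrho))+o(1)$. The original subsequence and $\varrho$ were arbitrary, so the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii) and (iii)]
Fix the scales $r_n$. By Proposition \ref{confinv}, the ratio $q$ is, up to $o(1)$, a function $q_n(K)$ of the hull. Lemma \ref{stable}(b) and a diagonal argument show that these functions are asymptotically equicontinuous for the convergence of hulls used in \cite[Lemma 3.5]{LSW03}. Hence every subsequence has a further one along which $q_n$ converges to a continuous function $q_\infty$.

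This function is invariant under dilations and under reflection. Since $q(s,s'')=q(s,s')q(s',s'')$, it is multiplicative under composition of the maps $\Phi_K$. It is close to $1$ on small hulls by Corollary \ref{hitcor}, and it is not identically $1$ by (\ref{restr}) and (\ref{bulk}).

It is shown in the proofs of \cite[Proposition 3.3 and Lemma 3.5]{LSW03} that the dilations of a single one-parameter semigroup of hulls generate a dense subsemigroup of the hulls attached to $(0,\infty)$. Every hull is a product of such a hull and a reflected one. Therefore $q_\infty(K)=\Phi_K'(0)^\alpha$ for some $\alpha>0$. Lemma \ref{ident} determines $\alpha$ from $\lambda$ and gives convergence to $SLE_\kappa$ along the subsequence. The limits do not depend on the subsequence, so the theorem follows.
\end{proof}

\section{Proof of the one-point estimate}\label{proofsec}

\subsection{Exploring toward a point}

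This section uses only Sections \ref{rwsec} and \ref{nearsec}. Let $\st_j$ be the set of states with $B_j\subset A$ and $a^+,b^+\in B_j$. If $B_j\subset A$ and $\gamma$ meets $B_j$, let $\gamma^j$ be the part of $\gamma$ between its first and last visits to $B_j$. Let $X_j\in\st_j$ be the state that remains when the rest of $\gamma$ is removed. Given the removed parts, $\gamma^j$ has the law $\Prob_{X_j}$. Any function of $X_j$ is taken to be zero if $\gamma$ misses $B_j$.

Let $X\in\st_j$ have domain $A$, and let $l\ge j$. Let $\omega_l(X)$ be the largest probability, over starting points with $|z|\ge R_{l+1}/4$, that the walk hits $B_l$ before leaving $A\cap B_{l+1}$. The complement of $A$ crosses the annulus $B_{l+1}\setminus B_l$, so a walk makes only $O(1)$ such attempts on average. Hence $u_{B_l}(z)\le C_1\omega_l(X)$ for $|z|\ge R_{l+1}/4$, with $C_1$ independent of $L$. Put
\[ \Xi_{j,l}(X)=\prod_{i=j}^{l-1}(C_1\omega_i(X))^{3/2}. \]
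This depends only on the component of the origin in $A\cap B_l$. The Markov property of the walk, and Corollary \ref{hitcor} with a radial cutoff, give
\begin{equation}\label{xi}
 u_{B_j}(z)^{3/2}\le\Xi_{j,l}(X)\quad\mbox{for }|z|\ge R_l/4,\qquad \hit(X,A\setminus B_l)\le C\,\Xi_{j,l}(X).
\end{equation}
The point of the next lemma is that the exponent is larger than $2$.

\begin{lemma}\label{memory}
There are $L$ and $\epsilon_2>0$ such that under $\Hyp(\epsilon_2,N)$, if $j\le l$ and $B_l\subset A$, then
\[ \E_s[\Xi_{j,l}(X_j)]\le C\,L^{-2.2(l-j)}. \]
\end{lemma}

\begin{proof}
We have $\omega_i(X_j)\le\omega_i(X_i)$. By the Markov property, it suffices to show that $\E_s[(C_1\omega_i(X_i))^{3/2}]\le L^{-2.2}$ for all large $i$ and $s\in\st_{i+1}$. The Beurling estimate gives $\omega_i\le CL^{-1/2}$. It is therefore enough to prove
\begin{equation}\label{two}
 \limsup\E_s[\omega_i(X_i)]\le CL^{-2},
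\end{equation}
with $C$ independent of $L$, along every sequence with $i\to\infty$ and $\epsilon_2\to0$.

If $S(0)\to0$, the expectation tends to zero by Lemma \ref{twoarm}. Otherwise we may assume that the states converge at scale $R_{i+1}$, and then $\gamma$ converges to $SLE_2$. By Corollary \ref{hitcor}, given $X_i$, the path $\gamma^i$ stays within $C_2R_i$ of the origin with probability at least $1/2$.

For a point $z$ of the limit domain $D$, let $U_r(z)$ be the image of $r\Disk$ under a conformal map $(\Disk,0)\to(D,z)$. If $\gamma$ meets $U_r(z)$, let $Y_{r,\rho}(z)$ be the largest probability that a Brownian motion started on $\partial U_\rho(z)$ hits $U_r(z)$ before $\gamma\cup\partial D$. Otherwise let $Y_{r,\rho}(z)=0$. By the invariance principle, the left side of (\ref{two}) is at most $2\E[Y_{C/L,\rho}(0)]$ for a small constant $\rho$. We will show that $\E[Y_{r,\rho}(z)]\le C_\rho r^2$ for all $z$.

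First fix the curve, and take a hyperbolic $r$-net of a hyperbolic ball much smaller than $\rho$. Each time a Brownian motion enters a disk $U_{Cr}(z)$ that meets $\gamma$, it has a positive chance of hitting $\gamma$ nearby. So on average it visits $O(1)$ such disks, with centers in the net, before hitting $\gamma$. By subharmonicity, the maximum in the definition of $Y$ is at most $C_\rho$ times an average over a set of starting points common to all $z$ in the ball. Hence the average of $Y_{r,\rho}$ over the ball is at most $C_\rho r^2$.

By conformal invariance, $\E[Y_{r,\rho}(z)]$ depends only on $\phi=\im\varphi(z)$. Covering a unit rectangle of the strip by such balls, we see that its integral over $\phi\in(0,\pi)$ is at most $C_\rho r^2$.

Finally, run $SLE_2$ for one unit of radial time as seen from $z$. The angle solves $d\phi=-\cot\phi\,dt+dB$ and is killed at $0$ and $\pi$. Its density at time one is bounded, uniformly in the starting point; see \cite[Section 2]{LWs}. By the Markov property and the distortion theorem, the integrated bound with a smaller $\rho$ gives the pointwise bound.
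\end{proof}

Let $f_0,\dots,f_J$ be functions of the path, where $f_k$ depends only on the set $\gamma\cap B_k$ and vanishes if this set is empty. If $B_j\subset A$, let
\[ F_j(s)=\E_s[f_0+\dots+f_j]=\E_s[F_j(X_j)]. \]
Let $\|F_j\|$ be the supremum of $|F_j|$ over $\st_j$, let $F_{-1}=0$, and put
\[ M_j=\sum_{i\le j}L^{-2.2(j-i)}(\|f_i\|+\|F_{i-1}\|). \]
The next lemma bounds the influence of distant parts of the domain. The bound involves the norms $\|F_i\|$, so it benefits from whatever cancellation they contain.

\begin{lemma}\label{local}
Assume $\Hyp(\epsilon_2,N)$. Let $X\in\st_j$, and let $X'$ be obtained from it by deleting $K$. If $\chi=0$ on $B_j$ and $\chi=1$ on $K^+$, then
\[ |F_j(X)-F_j(X')|\le C\,M_j\,\en(\chi;u_{B_j}^{3/2}). \]
\end{lemma}

\begin{proof}
For $Y\in\st_i$, let $\Delta_i(Y)$ be the maximum of $|F_i(Y)-F_i(Y')|$ over the states $Y'$ that lie between $Y$ and $Y$ with $K$ deleted. By (\ref{restr}), the two paths can be coupled to coincide except with probability $\hit(Y,K)$. Since $F_i(Y)=\E_Y[f_i+F_{i-1}(X_{i-1})]$,
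\[ \Delta_i(Y)\le2\hit(Y,K)\,(\|f_i\|+\|F_{i-1}\|)+\E_Y[\Delta_{i-1}(X_{i-1})]. \]
Iterate this from $i=j$. By Corollary \ref{hitcor} and (\ref{xi}), $\hit(X_i,K)\le C\,\Xi_{i,j}(X_i)\,\en(\chi;u_{B_j}^{3/2})$, where the last factor is computed in $X$. Now apply Lemma \ref{memory}.
\end{proof}

We say that $X,X'\in\st_j$ {\em match in $B_l$} if they have the same marked edges and the same component of the origin in $B_l$. Deleting the complement of $B_l$ from both, we then obtain
\begin{equation}\label{match}
 |F_j(X)-F_j(X')|\le C\,M_j\,\Xi_{j,l}(X).
\end{equation}

We need one more fact about LERW, which will be proved in \S\ref{lerwsec}. For a marked domain containing the origin, let
\[ {\cal G}(D)=\crad_D(0)^{-3/4}\sin^3(\im\varphi(0)), \]
where $\crad$ denotes the conformal radius.

\begin{proposition}\label{lerw}
Suppose $s_n$ and $\tilde s_n$ converge at scale $r_n=R_{j_n}$ to marked domains $D,\tilde D$ containing the origin, and that the complements of their lattice domains are connected. There is a $C$, depending only on the limits, such that the following holds for all large $m$. Let $j=j_n-m$, and let $\Psi=\Psi_n$ be a function on $\st_j$ that is invariant under reversal and under rotation by $\pi/2$. Suppose $|\Psi|\le1$, and $|\Psi(X)-\Psi(X')|\le\Xi_{j,l}(X)$ whenever $X,X'$ match in $B_l$. Then
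\[ \limsup_{n\to\infty}\left|\frac{\E^0_{s_n}[\Psi(X_j)]}{{\cal G}(D)}-\frac{\E^0_{\tilde s_n}[\Psi(X_j)]}{{\cal G}(\tilde D)}\right|\le C\,L^{-2.1m}. \]
\end{proposition}

The proof evaluates $\Psi$ only on subdomains of the given domains and on their rotations.

\subsection{Proof of Theorem \ref{onepoint}}

\begin{proposition}\label{decay}
There are $\epsilon_*,J_0,C$ such that the following holds under $\Hyp(\epsilon_*,N)$ for $J\ge J_0$. Suppose that for $k\ge1$ the function $f_k$ is invariant under rotation by $\pi/2$ and $\|f_k\|\le a_kR_k^{-2}$. Let $f_0=\beta\,1\{0\in\gamma\}$, with $\beta$ chosen so that $F_J(\Lambda_{R_J})=0$. Then
\[ \|F_j\|\le C\,\bar a_jR_j^{-2},\qquad\mbox{where }\ \bar a_j=\max_ka_kL^{-\delta|j-k|}. \]
\end{proposition}

\begin{proof}
If not, there is a sequence of examples with $\epsilon_n\to0$, $J_n\to\infty$, and $\max_j\|F_j\|R_j^2/\bar a_j\to\infty$. Let $j_n$ attain the maximum, and normalize so that $\|F_{j_n}\|=1$. Then
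\begin{equation}\label{norm}
 \|F_i\|\le L^{-2(i-j_n)+\delta|i-j_n|},
\end{equation}
and for $i\ge1$ the norm $\|f_i\|$ is at most $o(1)$ times the right side. Note also that $\|f_0\|=|\beta|=\|F_0\|$.

Suppose first that $j_n$ is bounded along a subsequence. Then $|\beta|\ge1-o(1)$. On a fixed state the model converges to LERW, so (\ref{norm}) gives $\Prob^0_s\{0\in\gamma\}\le CR_i^{-2+\delta}$ whenever $B_i\subset A$. This contradicts (\ref{lower}).

Hence $j_n\to\infty$, and we work at scale $r_n=R_{j_n}$. By (\ref{norm}), $M_{j_n-m}\le CL^{(2+\delta)m}$. Suppose $s_n$ converges to a domain containing the origin. Then $F_{j_n-m}(s_n)$ is defined for large fixed $m$, and it changes by $o(1)$ when $m$ is changed. We denote it by $F(s_n)$.

{\em Up to $o(1)$, $F(s_n)$ depends only on the limit of $s_n$.} Choose $l=j_n-m_0$ so that $B_l/r_n$ is compactly contained in the limit domain, and let $j=j_n-m$. By (\ref{match}) and Lemma \ref{memory}, deleting the complement of $B_l$ from $X_j$ changes $\E[F_j(X_j)]$ by $O(L^{(\delta-0.2)m})$. After the deletion we have a bounded function of $\gamma^l$, to which Lemma \ref{stable}(a) applies. Let $n\to\infty$ and then $m\to\infty$.

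{\em For fixed $m$ and $j=j_n-m$, we have $F(s_n)=\E^0_{s_n}[F_j(X_j)]+o(1)$.} By Corollary \ref{sle2}, we can couple our path and the LERW so that both converge almost surely to the same $SLE_2$. When this curve, run from either end, first touches a given closed disk, it enters the open disk at once. To see this, note that the radius to the tip is a quasigeodesic of the slit domain. After uniformization, the disk therefore contains hyperbolic balls of fixed size that approach the tip nontangentially, and scaling and Blumenthal's law apply. It follows that either both paths eventually miss $B_j$, or the two sequences of states $X_j$ have the same limit. The previous paragraph and bounded convergence give the claim.

We now apply Proposition \ref{lerw} to $\Psi=F_j/(CM_j)$ and let $m\to\infty$. By the first claim, we may choose approximations from the inside whose complements are connected. Since $2+\delta<2.1$, we obtain
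\begin{equation}\label{rankone}
 F(s_n)/{\cal G}(D)-F(\tilde s_n)/{\cal G}(\tilde D)\to0
\end{equation}
for any two convergent sequences.

Choose $s_n\in\st_{j_n}$ with $|F_{j_n}(s_n)|=1$. By (\ref{norm}), the path meets $B_{j_n-1}$ with probability bounded below. Lemma \ref{twoarm} gives $S(0)\ge c$, so a subsequence of $s_n$ converges. If $J_n-j_n$ is constant along a further subsequence, take $\tilde s_n=\Lambda_{R_{J_n}}$. Then $F(\tilde s_n)\to0$, which contradicts (\ref{rankone}). Otherwise take $\tilde s_n=\Lambda_{L^kr_n}$ with $k$ fixed. Then $|F(\tilde s_n)|\le L^{-(2-\delta)k}+o(1)$, while ${\cal G}(\tilde D)=cL^{-3k/4}$. For large $k$ this again contradicts (\ref{rankone}).
\end{proof}

We can now prove Theorem \ref{onepoint}. Translate $z$ to the origin. For $k\ge1$, let $f_k$ be the $g$-weighted mass of the loops rooted at $0$ that meet $\gamma$ and lie in $B_k$ but not in $B_{k-1}$. Then $\beta=\beta(g)$. By the Gaussian bounds for simple random walk, we can take $a_k=C$ in general. In the two special cases we can take $a_k=C\min\{1,r/R_k\}$ and $a_k=C\min\{1,R_k/r\}$, respectively.

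Let $j$ be the largest index with $R_j\le\max\{1,d(0)/4\}$. Then $F(s,0;g)$ is $F_j(s)$ plus the contribution of the loops that leave $B_j$. By Lemma \ref{twoarm},
\[ |F_j(s)|\le\|F_j\|\,\Prob_s\{\gamma\cap B_j\ne\emptyset\}\le C\,\bar a_j\,d(0)^{-2}S(0)^{3/2}. \]
The loops that leave $B_j$ contribute at most $Cd(0)^{-2}S(0)^{3/2}$, by Lemmas \ref{loops}(a) and \ref{twoarm}. They also contribute at most $Ca_jd(0)^{-2}$, by the same Gaussian bounds. This proves (a).

For (b), suppose $t(0)=-n\le-k_0$. The values of $d(0)$ in the two states differ by at most a factor of $2$, so we can use the same $j$ for both. By Lemma \ref{mixing}, except with probability $O(n^{-12})$, the two paths coincide up to their last visits to $W_{-n/2}$. On this event, deleting the complement of $W_{-n/2}$ makes the two states $X_j$ equal. Apply Lemma \ref{local} with $\chi$ a function of $t$. Since $M_j\le CR_j^{-2}$, Lemma \ref{bhp}(a) shows that the two values of $F_j(X_j)$ differ by $O(d(0)^{-2}e^{-cn})$. By Lemma \ref{loops}(a), the same bound holds for the mass of the loops rooted at $0$ that leave $W_{-n/2}$.

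Hence $|F(s,z;g)-F(s',z;g)|\le Cd(z)^{-2}|t(z)|^{-12}$; for bounded $n$ this follows already from (a). Interpolating with (a) gives the bound
\[ C\,|t(z)|^{-2}\,d(z)^{-2}\,\big(S(z)^{5/4}+S'(z)^{5/4}\big), \]
where $S'$ refers to $s'$. Summing with the help of (\ref{window}) proves (b). \qed

\subsection{Local observables of the loop-erased walk}\label{lerwsec}

It remains to prove Proposition \ref{lerw}. All paths in this subsection are LERW. We write $\xi\subset\gamma$ if $\xi$ or its reversal is a subpath of $\gamma$. Fix a lattice disk $A_0$ about the origin, of radius $\rho_*r_n$, that is well inside both domains. For $\rho<\rho_*/10$, let $B$ be the lattice disk of radius $2\rho r_n$, and define the measure
\[ \Pi_\rho=\sum_{a',b'}Z^0(B,a',b')\,\Prob^0_{(B,a',b')}. \]
It is obtained by erasing the loops of random walk excursions in $B$. The excursions that come within $\rho r_n+1$ of the origin have total mass $O(1)$.

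\begin{lemma}\label{arc}
There are numbers $T_n(\xi)$, the same for $s_n$ and $\tilde s_n$, such that for all self-avoiding paths $\xi$ with at least one edge that stay within $\rho r_n+1$ of the origin,
\[ \Big|\frac14\sum_{k=0}^3\Prob^0_{i^ks_n}\{\xi\subset\gamma\}-{\cal G}(D)\,T_n(\xi)\Big|\le(C\rho^{5/2}+o(1))\,\Pi_\rho\{\xi\subset\gamma\}. \]
Here $i^ks_n$ is the rotated state, and $o(1)$ is uniform in $\xi$ as $n\to\infty$ with $\rho$ fixed.
\end{lemma}

\begin{proof}
{\em Step 1: a determinant.} Let $w$ be the center of a face bordering an edge of $\xi$, and draw a dual ray from $w$ to infinity. Give weight $-1/4$ to the edges that cross the ray and $1/4$ to the others. Let $\hat G_A$ be the Green's function for these weights, and let $m_A^{\rm odd}$ be the mass of the loops in $A$ that wind an odd number of times around $w$.

For a matrix $G$ and vectors $u,v$ indexed by $\xi$, let $\Det(G,u,v)$ be the determinant of $G$ with the columns of the two endpoints of $\xi$ replaced by $u$ and $v$. Put $u=\pm\hat G_A(\cdot,a^+)$ and $v=\pm\hat G_A(\cdot,b^+)$. We choose the signs so that their product is the sign of a self-avoiding path from $a$ to $b$ that has $w$ on its left. Then
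\begin{equation}\label{fomin}
 Z^0(s)\,\Prob_s^0\{\xi\subset\gamma\}=\sigma(\xi)\,4^{-|\xi|}\,e^{2m_A^{\rm odd}}\,\Det(\hat G_A,u,v),
\end{equation}
where $\sigma(\xi)=\pm1$ does not depend on $s$.

This is the identity of \cite{BLV} in a different form, and we recall why it holds. By Cramer's rule, $\Det$ is the product of $\det\hat G_A|_\xi$, which is the signed loop weight of $\xi$, and the $2\times2$ determinant of signed walks off $\xi$ from its endpoints to $a,b$. By Fomin's identity, the product with the weight of $\xi$ is the signed weight of the paths $\gamma$ that traverse $\xi$ forwards, minus that of the paths that traverse it backwards. These two classes pass on opposite sides of $w$, so their signs are opposite. Finally, every odd loop meets $\gamma$, which accounts for the exponential.

{\em Step 2: reduction to $\partial B$.} Let $H(z,e)$, for $z\in\xi$ and $e$ in the outer boundary $\partial B$, be the signed exit distribution from $B$. Let $\Gamma$ be the restriction of $\hat G_A$ to $\partial B$. On $\xi$ we have $\hat G_A=\hat G_B+H\Gamma H^T$, and $u,v$ are obtained by applying $H$ to their values on $\partial B$. Put
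\[ \Theta=H^T(\hat G_B|_\xi)^{-1}H,\qquad Y=(1+\Gamma\Theta)^{-1},\qquad \Det_B(e,e')=\Det(\hat G_B,H(\cdot,e),H(\cdot,e')). \]
Write $(u\wedge v)(e,e')=u(e)v(e')-v(e)u(e')$. Since $(\hat G_A|_\xi)^{-1}H=(\hat G_B|_\xi)^{-1}HY$, Cramer's rule gives
\begin{equation}\label{bdry}
 \Det(\hat G_B+H\Gamma H^T,Hu,Hv)=\frac12\det(1+\Gamma\Theta)\sum_{e,e'}\Det_B(e,e')\,(Yu\wedge Yv)(e,e').
\end{equation}
This identity is algebraic, and it holds for every matrix $\Gamma$ for which $Y$ exists. Let $\|\xi\|=\sum_{e,e'}|\Det_B(e,e')|$. By (\ref{fomin}) applied in $B$,
\begin{equation}\label{xinorm}
 4^{-|\xi|}\,e^{2m_B^{\rm odd}}\,\|\xi\|\le\Pi_\rho\{\xi\subset\gamma\}.
\end{equation}

The entry $\Theta(e,e')$ is the signed weight of the excursions in $B$ from $e$ to $e'$ that meet $\xi$. Hence $\sum|\Theta(e,e')|\le C$. Let $\Gamma_0,Y_0$ be the matrices for $A_0$. Then $1-Y_0$ is the signed kernel for walking from $\partial B$ to $\xi$ and back to $\partial B$, so $Y_0$ has norm at most $2$ on $\ell^\infty$.

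The number $\log\det(1+\Gamma_0\Theta)$ is the signed mass of the loops in $A_0$ that meet both $\xi$ and $\partial B$. Each round trip has a chance at least $c/\log(1/\rho)$ of leaving $A_0$. So the trace formula in the proof of Lemma \ref{loops} bounds the determinant by $C\log^C(1/\rho)$.

For an antisymmetric function $\Omega$ on $\partial B\times\partial B$, let $\Det_0(\Omega)$ be the right side of (\ref{bdry}) with $\Gamma=\Gamma_0$, extended linearly from $\Omega=u\wedge v$. Then
\begin{equation}\label{d0}
 |\Det_0(\Omega)|\le C\log^C(1/\rho)\,\|\xi\|\,\sup|\Omega|.
\end{equation}
Suppose the entries of $\Gamma-\Gamma_0$ are bounded by a small number $\eta$. Expanding in powers of $Y_0(\Gamma-\Gamma_0)\Theta$, we see that the determinant changes by a factor $1+O(\eta)$ and that $Y-Y_0$ has norm $O(\eta)$. So (\ref{bdry}) differs from $\Det_0(u\wedge v)$ by at most $C\eta$ times the bound in (\ref{d0}).

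{\em Step 3: column operations.} It suffices to consider a sequence of paths $\xi$ along which $w/r_n$ converges. We may also assume that $\rho$ is small, by reducing the allowed range of $\rho$. We now measure distances in units of $r_n$.

Let $g_w:D\to\Disk$ be conformal, with $g_w(w)=0$, $g_w(a)=e^{2i\nu_a}$, $g_w(b)=e^{2i\nu_b}$, and $0<\nu_b-\nu_a<\pi$. Divide $u$ and $v$ by the values of $G_A(\cdot,a^+)$ and $G_A(\cdot,b^+)$ next to $w$. They then converge, on the double cover branched at $w$, to
\[ U_a=2\re\frac{\zeta_a}{1-\zeta_a^2},\qquad \zeta_a=e^{-i\nu_a}\sqrt{g_w(z)}, \]
and to the analogous function $U_b$. Indeed, a subsequential limit of $u$ is an odd harmonic function on the cover that is dominated by the Poisson kernel. So it is a multiple of $U_a$. The multiple is $1$, because a walk started near $a$ and conditioned to exit at $a$ is unlikely to wind around $w$.

Write $\zeta=\sqrt{z-w}$ and $\zeta'=\sqrt{z'-w}$. A bounded odd harmonic function has an expansion $\sum_{k\ge0}\re(c_k\zeta^{2k+1})$. The leading terms of $U_a$ and $U_b$ span the functions $\re(c\zeta)$.

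The difference $(\hat G_A-\hat G_{A_0})(z,z')$ is bounded on the inner half of $A_0$ and is harmonic, for the signed weights, in each variable. Every subsequential limit therefore has the form
\[ U_a(z)\,h_1(z')+U_b(z)\,h_2(z')+O(|\zeta|^3|\zeta'|). \]
Subtracting multiples of $u$ and $v$ from the other columns does not change $\Det$. Hence in (\ref{bdry}) we may replace $\Gamma$ by a matrix whose entries are within $C\rho^2+o(1)$ of those of $\Gamma_0$.

By \cite[Theorem 1.4]{BLV}, $e^{2m_A^{\rm odd}}$ is asymptotic to a constant times $\crad_{D_A}(w)^{1/4}$, and the same holds for $B$. On $\partial B$ we have $U_a\wedge U_b=O(\rho)$. Combining these facts with (\ref{fomin}), Lemma \ref{conv}(a), and Step 2, we obtain
\begin{equation}\label{expand}
 \Prob^0_{s_n}\{\xi\subset\gamma\}=\sigma(\xi)4^{-|\xi|}e^{2m_B^{\rm odd}}
 \Big[\crad_B(w)^{-1/4}\Det_0(\Omega_w)+\big(O(\rho^{5/2})+o(1)\big)\|\xi\|\Big],
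\end{equation}
where $\Omega_w=c\crad_D(w)^{1/4}\sin^2(\nu_b-\nu_a)\,U_a\wedge U_b$. The error is in fact of order $\rho^{3-1/4}\log^C(1/\rho)$.

{\em Step 4: averaging over rotations.} From the formula for $U_a$ and $U_b$, on $\partial B\times\partial B$ we have
\[
 \Omega_w=c_0(w)\im(\bar\zeta\zeta')+\re\big[c_1(w)(\bar\zeta\zeta'^3-\zeta^3\bar\zeta')\big]
 +\re\big[c_2(w)(\zeta\zeta'^3-\zeta^3\zeta')\big]+O(\rho^3).
\]
The coefficients are smooth in $w$, and $c_0(0)$ is an absolute constant times ${\cal G}(D)$. Rotating the domain by $\pi/2$ replaces $c_k(w)$ by $i^{-k}c_k(-iw)$. Since $|w|=O(\rho)$, the average over the four rotations is $c_0(0)+O(\rho^2)$ for $k=0$ and $O(\rho)$ for $k=1,2$. So the average of $\Omega_w$ is $c\,{\cal G}(D)\im(\bar\zeta\zeta')+O(\rho^3)$. The functional $\Det_0$ does not depend on the state. The lemma now follows from (\ref{expand}), (\ref{d0}), and (\ref{xinorm}).
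\end{proof}

\begin{proof}[Proof of Proposition \ref{lerw}]
We will write $\Psi(X_j)$ as a sum of functions of single subpaths. For $k>j$, a {\em $k$-arc} is a maximal subpath of $\gamma$ in $B_k$ that meets $B_j$, together with the two adjacent vertices outside $B_k$. For a $k$-arc $\xi$, let $X(\xi)\in\st_j$ be obtained from $B_k$ by removing the parts of $\xi$ before its first and after its last visit to $B_j$. Let $\Sigma_k$ be the sum of $\Psi(X(\xi))$ over the $k$-arcs, and let $n_k$ be their number.

Suppose $\gamma^j\subset B_k$, and let $l\le k$ be the largest index with $\gamma^l\subset B_k$. Then there is exactly one $k$-arc $\xi$, and $X(\xi)$ matches $X_j$ in $B_l$. Hence $|\Sigma_k-\Psi(X_j)|\le\Xi_{j,l}(X_j)$. If $l<k$, then $\gamma^{l+1}$ leaves $B_k$ in one of the two parts that are removed in forming $X_l$. By (\ref{xi}) and Lemma \ref{memory}, this has conditional probability $O(L^{-2.2(k-l)})$ given $X_k$. Applying Lemma \ref{memory} again from $X_l$ and summing over $l$, we get
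\[ \E\big[|\Sigma_k-\Psi(X_j)|;\ \gamma^j\subset B_k\mid X_k\big]\le C(k-j)\,L^{-2.2(k-j)}. \]

The event that $\gamma^j$ leaves $B_k$ has conditional probability $O(L^{-2.2(k-j)})$, and on it we use $|\Sigma_k|\le n_k$. The number $n_k$ is at most the number of crossings of $B_k\setminus B_{k-1}$ by the underlying random walk, which has an exponential tail. By H\"older's inequality, the integral of $1+n_k$ over this event is $O(L^{-2.1(k-j)})$.

Let $\rho_k=R_{k+1}/r_n$, and let $k_*$ be the largest $k$ for which $\rho_k$ is in the range of Lemma \ref{arc}. The estimates above show that replacing $\Psi(X_j)$ by $\Sigma_{k_*+1}$ changes its mean by $O(L^{-2.1m})$, for both $s_n$ and $\tilde s_n$.

Put $\Sigma_j=0$. Each $k$-arc lies in a unique $(k+1)$-arc, so we can write
\[ \Sigma_{k+1}-\Sigma_k=\sum_\xi h_k(\xi)\,1\{\xi\subset\gamma\}. \]
Here $\xi$ ranges over the possible unoriented $(k+1)$-arcs, and $h_k$ is invariant under rotation by $\pi/2$. For $k>j$, the sum $\sum_\xi|h_k(\xi)|1\{\xi\subset\gamma\}$ equals $|\Sigma_{k+1}-\Sigma_k|$ if $\gamma^j\subset B_k$, and it is at most $2n_k$ otherwise. For $k=j$ it is at most $n_{j+1}$. The same estimates, applied under $\Pi_{\rho_k}$, give
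\[ \sum_\xi|h_k(\xi)|\,\Pi_{\rho_k}\{\xi\subset\gamma\}\le C\,L^{-2.1(k-j)}. \]
By Lemma \ref{arc}, the upper limit in the proposition is at most
\[ C\,L^{-2.1m}+C\sum_{k=j}^{k_*}\rho_k^{5/2}L^{-2.1(k-j)}\le C\,L^{-2.1m}, \]
since $\rho_k=L^{k+1-j-m}$.
\end{proof}

\end{document}
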